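\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}

\title[Concentration of the cohomology of moduli spaces]{The cohomology of the moduli space of curves concentrates near the middle degree}
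\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the formula of Harer and Zagier, the rational cohomology of the moduli space of curves of genus $g$ has total dimension at least $(2g)!\,e^{-O(g)}$. We prove that almost all of it lies in degrees $3g+o(g)$. More precisely, for any $\eps>0$ the proportion lying outside the degrees $(3\pm\eps)g$ tends to zero faster than any exponential in $g$. It follows that almost all of the primitive invariant stable homology of Kontsevich's associative Lie algebra in weight $w$ lies in degrees $w/4+o(w)$.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}

Kontsevich \cite{k1,k2} attached a Lie algebra of symplectic derivations to each of the commutative, Lie and associative operads. He expressed their stable homologies through graph homology, the cohomology of $\mathrm{Out}\,F_n$, and the cohomology of the moduli spaces of curves. Morita, Sakasai and Suzuki \cite{mss} computed the Euler characteristics in low weights and deduced the existence of many new classes. An Euler characteristic, however, does not tell in which degrees the classes lie. In this paper we answer that question asymptotically in the associative case.

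Let $\M_g^m$ be the moduli space of curves of genus $g$ with $m$ labeled marked points, and put $\M_g=\M_g^0$. Harer and Zagier \cite{hz} proved that its integral Euler characteristic satisfies
\begin{equation}\label{eq:hz}
|e(\M_g)|\sim \frac{(2g)!}{2g^2(2\pi)^{2g}}\qquad(g\to\infty).
\end{equation}
The known classes account for a negligible part of this number. First, up to degree about $2g/3$ the cohomology is stable \cite{h85,mw}, and there it grows subexponentially. Secondly, it vanishes in degrees $\ge 4g-5$ \cite{h86,mss1,cfp}. Thirdly, Chan, Galatius and Payne \cite{cgp} found exponentially many classes in degree $4g-6$, and Payne and Willwacher \cite{pw} did so in many nearby degrees. Finally, Borinsky \cite{bo} showed that the top weight cohomology grows superexponentially, in unspecified degrees. His lower bound is at best about the square root of \eqref{eq:hz}. We know of no earlier result which locates the bulk of the cohomology.

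We show that the bulk lies near the complex dimension $3g-3$. Let $H$ denote the local system given by the first cohomology of the curve.

\begin{thm}\label{thm:main}
Let $\eps,A>0$. For all sufficiently large $g$,
$$
\sum_{|k-3g|\ge\eps g}\dim H^k(\M_g;\Q)\le e^{-Ag}(2g)!.
$$
The same bound holds for $H^k(\overline{\M}_g;\Q)$, and for $H^k(\M_g;H^{\otimes i})$ with $i\le Ag/\log g$.
\end{thm}

Comparison with \eqref{eq:hz} gives the following at once.

\begin{cor}\label{cor:main}
There is a sequence $\eps_g\to0$ such that the proportion of $H^*(\M_g;\Q)$ lying in degrees $|k-3g|\le\eps_g g$ tends to $1$. In particular there are degrees $k_g=3g+o(g)$ such that, for large $g$,
$$
\dim H^{k_g}(\M_g;\Q)\ge \frac{(2g)!}{g^3(2\pi)^{2g}}.
$$
\end{cor}

Let $\mathfrak a^+_\infty$ be the stable Lie algebra of symplectic derivations of positive degree of the free associative algebra. For even $w$, Kontsevich's theorem (see \cite[Section 7]{mss}) states that
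\begin{equation}\label{eq:kon}
PH_k(\mathfrak a_\infty^+)^{\mathrm{Sp}}_w\cong\bigoplus_{2g-2+m=w/2,\ m>0}H^{w-k}(\M_g^m;\Q)^{\mathfrak S_m}.
\end{equation}

\begin{thm}\label{thm:a}
Let $\eps,A>0$. For all sufficiently large even $w$,
$$
\sum_{|k-w/4|\ge\eps w}\dim PH_k(\mathfrak a_\infty^+)^{\mathrm{Sp}}_w
\le e^{-Aw}\dim PH_*(\mathfrak a_\infty^+)^{\mathrm{Sp}}_w .
$$
\end{thm}

The closest earlier work is McMullen's theorem that $\M_g$ is K\"ahler hyperbolic \cite{mc}. By Gromov's argument \cite{gr} (see also \cite{df}), it implies that the $L^2$-Betti numbers of the mapping class group vanish outside degree $3g-3$. L\"uck's theorem \cite{lu} transfers this to towers of finite coverings of a fixed $\M_g$, but says nothing about $\M_g$ itself. We let the genus play the role of the covering degree, in the spirit of \cite{abb}.

The proof has two parts. The Betti numbers are bounded by the size of a Thom form of the diagonal on Teichm\"uller space, multiplied by the number of mapping classes which this form sees. A heat flow makes the relevant components of the form small (Section~\ref{sec:flow}). The ordinary heat flow would see too many mapping classes, so we confine it by a drift given by the energy of harmonic maps. A typical surface of large genus has few mapping classes of small energy (Section~\ref{sec:count}), because it has few short geodesics.

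\section{Preliminaries}\label{sec:pre}

Throughout, $C$ and $c$ are positive \emph{absolute} constants, which may change from line to line. Dependence on a parameter is indicated, as in $C(R)$. We assume $g\ge3$ and put $n=3g-3$. We write $\Mg$ for the mapping class group and $\T$ for the Teichm\"uller space. Cohomology of moduli spaces is orbifold cohomology, with real coefficients. The trace norm of a bilinear form $B$ is denoted by $|B|_1$. If $q,q'$ are positive semidefinite, then
\begin{equation}\label{eq:tn}
|B(v,v')|^2\le q(v)q'(v')\ \text{ for all }v,v'\quad\Longrightarrow\quad |B|_1\le(\tr q\,\tr q')^{1/2}.
\end{equation}

For a stable graph $\Gamma$ of genus $g$, let $g_v$ and $m_v$ be the genus and valence of a vertex $v$, and put $a_v=2g_v-2+m_v$. Let $G_\Gamma$ be the orbifold fundamental group of $(\prod_v\M_{g_v}^{m_v})/\Aut\Gamma$.

\begin{lem}\label{lem:graphs}
Let $m\ge1$, and let $\Gamma$ run over the stable graphs of genus $g$ with $m$ edges.
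\begin{enumerate}
\item[(i)] $\sum_\Gamma|\Aut\Gamma|^{-1}\prod_v a_v!\le C^g(2g)!\,g^{-m/3}$.
\item[(ii)] For $r\ge1$, $\dim H^*(\M_h^r/\mathfrak S_r;V)\le C^{h+r}(2h)!\dim V$ for any local system $V$. The same holds for $\M_h^r$ with an extra factor $r!$.
\item[(iii)] $\sum_\Gamma\dim H^*(G_\Gamma;V_\Gamma)\le C^g(2g)!\,g^{-m/3}\max_\Gamma\dim V_\Gamma$ for any modules $V_\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $\Gamma$ has $p_0$ vertices of genus $0$ and $p_+$ of positive genus. Put $p=p_0+p_+$ and $b=m-p+1$. From $2m\ge3p_0+p_+$ we get $m\le 3b+2p_+$. For given $p$, the sum is at most $(2m-1)!!/p!\le C^gg^b$ times a sum of at most $C^g$ terms
$$
\prod_v\frac{a_v!}{m_v!}\le C^g\prod_v(2g_v)!\le C^g(2g-2b-2p_+)!\le C^g(2g)!\,g^{-2b-2p_+}.
$$

(ii) The group acts properly on a contractible complex with one orbit of cells for each ribbon graph of genus $h$ with $r$ faces and valences $\ge3$ \cite{h86}. Such a graph has at most $3(2h-2+r)$ edges. It arises from one of at most $(4h-1)!!$ graphs with one vertex and one face by inserting a spanning tree and a dual spanning tree. This can be done in at most $C^{h+r}$ ways.

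(iii) Use the product of these complexes. An orbit of cells is a graph $\Gamma$ with a ribbon graph at each vertex, whose faces are matched with the half-edges at that vertex. An automorphism of this object is determined by the image of one ribbon half-edge and by a rotation of one face for each edge of a spanning tree of $\Gamma$. The face degrees have sum at most $12g$, so there are at most $C^g$ automorphisms. Hence the number of objects is at most $C^g$ times their orbifold count, to which (i) applies.
\end{proof}

Fix small absolute constants $0<\ell_0\ll\ell_1\ll1$. Let $U\subset\T$ be the set of surfaces with systole $>\ell_0/4$. For $x\in U$, let $n_D(x)$ be the number of closed geodesics of length $\le D$. We write $\vol_0$ for the Weil--Petersson volume. We use the estimates
\begin{equation}\label{eq:vol}
V_{h,r}\le C^{h+r}(2h-2+r)!,\qquad V_{h,r}(L_1,\dots,L_r)\le e^{\sum L_j}V_{h,r}
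\end{equation}
for the volumes of moduli spaces. They follow from \cite{gru} and \cite[Section 3]{mi2}.

\begin{lem}\label{lem:good}
There are $\Mg$-invariant sets $U'=U'_g\subset U$ such that, as $g\to\infty$,
\begin{enumerate}
\item[(i)] $\sup_{U'}n_D=o(g)$ for each fixed $D$;
\item[(ii)] $\vol_0((U\setminus U')/\Mg)\le e^{-j(g)g}(2g)!$, where $j(g)\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
On a surface in $U$, at most $C(D)$ closed geodesics of length $\le D$ meet a given unit ball. So if $n_D\ge g/D$, we can choose $m\ge c(D)g$ of them far apart from each other. Each contains a simple essential loop. Straightening these loops gives $m$ disjoint simple closed geodesics of length $\le D$. By Mirzakhani's integration formula \cite{mi1}, \eqref{eq:vol} and Lemma~\ref{lem:graphs}(i), such surfaces have volume at most $C(D)^g(2g)!\,g^{-m/3}$. This is at most $e^{-Dg}(2g)!$ for large $g$. Now let $D=j(g)$ tend to infinity slowly, and put $U'=\{x\in U: n_D(x)<g/D\}$.
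\end{proof}

\section{The Weil--Petersson geometry, uniformly in the genus}\label{sec:wp}

Let $Y$ be the hyperbolic surface underlying $y\in\T$. A tangent vector at $y$ is a harmonic Beltrami differential $\mu$. The Weil--Petersson metric is $\|\mu\|^2=\int_Y|\mu|^2$, with K\"ahler form $\omega_0$. Sending $\mu$ to the conformal structure with Beltrami coefficient $\mu$ gives a holomorphic chart in which the first derivatives of the metric vanish at the origin \cite{ah}. Hessians may therefore be computed in this chart.

Suppose that a map from $Y$ has energy density $e$ and Hopf differential $\varphi$, divided by the metric, so that $|\varphi|\le e/2$. Its energy for the conformal structure $\mu$ is
\begin{equation}\label{eq:energy}
\int\frac{(1+|\mu|^2)e-4\re(\mu\varphi)}{1-|\mu|^2}.
\end{equation}

Call a simple closed geodesic $\gamma$ \emph{short} if $\ell_\gamma\le\ell_0$. Sums over $\gamma$ will run over the short geodesics. Let $N(y)\le n$ be their number, and put
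$$
S(y)=\sum_\gamma\ell_\gamma^{-1},\qquad W(y)=\sqrt{N(y)S(y)}.
$$
The collars $C_\gamma=\{p:\ell_\gamma\cosh d(p,\gamma)<\ell_1\}$ are disjoint annuli. Their complement $Y_0$ has injectivity radius $\ge c$. Define
$$
\K(p)=\sup_{\|\mu\|=1}|\mu(p)|^2,\qquad P_\gamma(p)=\sum_{\tilde\gamma}\cosh^{-2}d(\tilde p,\tilde\gamma),\qquad Q_\gamma(\mu)=\int|\mu|^2P_\gamma,
$$
where $\tilde\gamma$ runs over the lifts of $\gamma$ to the hyperbolic plane. Then $\int\K=n$ and $\int P_\gamma=\pi\ell_\gamma$. Finally, put $|\mu|_\gamma^2=d\log\ell_\gamma(\mu)^2+d\log\ell_\gamma(i\mu)^2$.

\begin{lem}\label{lem:length}
For a short geodesic $\gamma$ the following hold.
\begin{enumerate}
\item[(i)] $0\le\Hess\ell_\gamma\le CQ_\gamma$ and $d\ell_\gamma^2\le C\ell_\gamma Q_\gamma$. Pointwise on $Y$, $|\nabla\ell_\gamma|\le CP_\gamma$.
\item[(ii)] $dd^c\log\ell_\gamma\ge d\log\ell_\gamma\wedge d^c\log\ell_\gamma$.
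\item[(iii)] $|\mu|\le C\|\mu\|$ on $Y_0$, and $|\mu|\le C\|\mu\|+|\mu|_\gamma$ on $C_\gamma$.
\item[(iv)] $\sup\K\le C(1+S)$ and $\int\K^2\le C(g+S)$.
\item[(v)] $\sum_\gamma P_\gamma\le C$ and $\tr Q_\gamma\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ell=\ell_\gamma$. The annular covering of $\gamma$ is a flat cylinder of circumference $1$ and height $\pi/\ell$. Its hyperbolic metric is $\varrho^2|dw|^2$, where $\varrho=\ell\cosh r$ and $r$ is the distance to the core. Let $\avg$ denote the flat average.

(i) Apply the Dirichlet principle and \eqref{eq:energy} to the height function. This gives $d\log\ell(\mu)=2\re\avg\mu$ and $\Hess\ell(\mu,\mu)\le4\ell\avg|\mu|^2=\frac4\pi Q_\gamma(\mu)$. The two gradient estimates follow from the first formula. Convexity is Wolpert's theorem \cite{wo2}.

(ii) Let $\lambda$ be the complex length of $\gamma$ in the quasi-Fuchsian group of a pair $(y',y)$. The quotient torus of the cyclic subgroup contains disjoint annuli of moduli $\pi/\ell(y')$ and $\pi/\ell(y)$. This gives Bers' inequality $1/\ell(y')+1/\ell(y)\le2\re(1/\lambda)$, with equality at $y'=y$. The right side is pluriharmonic in $y'$. Hence $dd^c(1/\ell)\le0$, which is (ii).

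(iii), (iv) The mean value inequality gives $\K\le C$ near $Y_0$ and $\K\le C/\ell$ on $C_\gamma$. On $C_\gamma$ write $\mu=\bar h/\varrho^2$ with $h$ holomorphic, and split $\mu=\mu_0+\mu_\perp$ according to the constant and nonconstant Fourier modes of $h$. The latter decay exponentially in the flat distance $t$ from $\partial C_\gamma$, while $1/\varrho\le C+t$. So $|\mu_\perp|\le C\|\mu\|$. The formula for $d\log\ell$ gives $\max|\mu_0|=|\mu|_\gamma$. This proves (iii). The map $\mu\mapsto\mu_0|_{C_\gamma}$ is an $L^2$-contraction of rank one. Therefore $\int_{C_\gamma}\K\le C$, and (iv) follows.

(v) Center a unit disc at the point of each $\tilde\gamma$ nearest to $\tilde p$. These discs are disjoint, and $e^{-2d(\tilde p,\cdot)}$ is integrable on the plane. Hence $\sum_\gamma P_\gamma\le C$.

Next, $\cosh^{-2}r$ is subharmonic where $\sinh r\ge1$. So $P_\gamma$ is subharmonic on each collar $C_\beta$, once the term of the core is removed in the case $\beta=\gamma$. By the maximum principle and $|\nabla\log P_\gamma|\le2$, we get $\sum_\beta\sup_{C_\beta}P_\gamma\le1+C\int P_\gamma\le C$. Since $\K\le C$ on $Y_0$ and $\int_{C_\beta}\K\le C$, we obtain $\tr Q_\gamma=2\int\K P_\gamma\le C$.
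\end{proof}

The next metric is McMullen's \cite{mc}. We need its properties with constants independent of $g$.

\begin{prop}\label{prop:metric}
There is a complete $\Mg$-invariant K\"ahler metric $\omega\ge\frac12\omega_0$ on $\T$ such that
\begin{enumerate}
\item[(i)] $\sup_Y|\mu|\le C|\mu|_\omega$;
\item[(ii)] $\omega=d\theta$ with $|\theta|_\omega\le C\sqrt g$;
\item[(iii)] $d\!\vol_\omega\le e^{C(g+W)}d\!\vol_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth nondecreasing function $\psi$ which equals $\log\ell+\mathrm{const}$ for $\ell\le\ell_0/2$ and vanishes for $\ell\ge\ell_0$. Put $\omega=\omega_0+\delta\sum_\gamma dd^c\psi(\ell_\gamma)$. We have $\sum Q_\gamma\le C\|\cdot\|^2$. So for a small absolute $\delta>0$, Lemma~\ref{lem:length}(i),(ii) give
$$
\tfrac12\|\mu\|^2+c\sum_\gamma|\mu|_\gamma^2\le|\mu|^2_\omega\le\|\mu\|^2+C\sum_\gamma Q_\gamma(\mu)/\ell_\gamma .
$$
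Now (i) follows from Lemma~\ref{lem:length}(iii). Thus $\omega$ dominates a multiple of the Teichm\"uller metric, and is complete.

By \cite{mc}, $\omega_0$ has a primitive which is an absolute multiple of the real part of $i$ times the Bers embedding, viewed as a quadratic differential on $Y$. Nehari's bound gives it sup norm $\le C$, and hence norm $\le C\sqrt g$. The form $d^c\sum\psi(\ell_\gamma)$ has $\omega$-norm $\le C\sqrt N$. This proves (ii).

The complex subspace on which all $|\mu|_\gamma$ vanish has codimension at most $N$. On it $\sup|\mu|\le C\|\mu\|$, so the restriction of $Q_\gamma$ has trace $\le C\ell_\gamma$, and that of $\omega$ has trace $\le Cg$. The full trace of $\omega$ is at most $C(g+S)$. Bound the determinant by the product of those of the two diagonal blocks, and each of these by the inequality of arithmetic and geometric means. The result is at most $\exp(Cg+C\sqrt{N(g+S)})$, which proves (iii).
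\end{proof}

\begin{prop}\label{prop:rho}
There is an equivariant smooth embedding $\rho:\T\to U$, equivariantly isotopic to the identity through maps preserving $U$, with the following properties.
\begin{enumerate}
\item[(i)] For any form $\alpha$, in the Weil--Petersson norms,
$$|\rho^*\alpha|^2d\!\vol_0\le e^{CW}\rho^*(|\alpha|^2d\!\vol_0).$$
\item[(ii)] The Teichm\"uller distance from $y$ to $\rho(y)$ is at most $C\log(2+S(y))$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth nondecreasing $\chi$ which equals $\sqrt\ell+\mathrm{const}$ for $\ell\le\ell_0/2$ and vanishes for $\ell\ge\ell_0$. Consider the Weil--Petersson gradient flow of $\sum\chi(\ell_\gamma)$. By Riera's formula \cite{ri}, $\langle\nabla\ell_\beta,\nabla\ell_\gamma\rangle\ge0$ for disjoint simple geodesics, and $\|\nabla\ell_\gamma\|^2\ge c\ell_\gamma$. So short geodesics never get shorter, and $\sqrt{\ell_\gamma}$ grows at rate $\ge c$ while $\ell_\gamma\le\ell_0/2$. The flow therefore exists for all positive time, and after an absolute time the systole is at least $\ell_0/2$. Let $\rho$ be the flow at that time.

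By Lemma~\ref{lem:length}, the Hessian of $\sum\chi(\ell_\gamma)$ has trace norm at most $C\sum\ell_\gamma^{-1/2}$. Along an orbit this integrates to at most $C\sum\log(1/\ell_\gamma(y))\le CW(y)$, which gives (i). The gradient has sup norm at most $C\max_\gamma\ell_\gamma^{-1/2}$, which integrates to (ii).
\end{proof}

In particular $U$ is contractible, and $U/\Mg$ has the cohomology of $\M_g$.

\section{The energy of harmonic maps}\label{sec:energy}

Let $x\in U$ and $y\in\T$, with underlying surfaces $X$ and $Y$. Let $E(x,y)$ be the energy of the harmonic map $f:Y\to X$ compatible with the markings. We recall the standard facts \cite{sy,el,wolf}. The map $f$ is a diffeomorphism depending smoothly on $(x,y)$. With $\cH=|\partial f|^2$ and $\cL=|\bar\partial f|^2$, the energy density is $e=\cH+\cL$ and the Jacobian is $J=\cH-\cL>0$. Moreover
\begin{equation}\label{eq:bochner}
\Delta\log\cH=2(J-1),\qquad \cH\ge1,\qquad \Delta e\ge-2e .
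\end{equation}
Put $E_0=4\pi(g-1)$, so that $E-E_0=2\int\cL$. Let $s$ be the Weil--Petersson gradient of $E$ in the variable $y$. By \eqref{eq:energy}, $\|s\|^2=16\int\cH\cL$. Thus $s$ vanishes exactly when $y=x$.

\begin{lem}\label{lem:E}
For $x\in U$ the following hold.
\begin{enumerate}
\item[(i)] $S(y)\le CE$.
\item[(ii)] $8(E-E_0)\le\|s\|^2$, $E\le E_0+C\sqrt g\,\|s\|$, and $\int\K e\le n+C\sqrt E\,\|s\|$.
\item[(iii)] $|\int_Y u\circ f-\int_Xu|\le \mathrm{Lip}(u)\,E$ for any Lipschitz function $u$ on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The collar $C_\gamma$ has modulus $\ge c/\ell_\gamma$, and each of its circles is mapped to a loop of length $\ge\ell_0/4$.

(ii) The first inequality follows from $\cH\ge1$. Multiplying the first equation of \eqref{eq:bochner} by $\cH-1$ and integrating gives $\int(\cH-1)^2\le\int\cH\cL$. Also $\int\cL^2\le\int\cH\cL$. Hence $\|e-1\|_{L^2}\le\|s\|/2$. Now apply the Cauchy--Schwarz inequality, together with (i) and Lemma~\ref{lem:length}(iv).

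(iii) By \eqref{eq:bochner}, the difference equals $\frac12\int\langle\nabla(u\circ f),\nabla\log\cH\rangle$, and
$$\int|\nabla\log\cH|^2=2\int(1-J)\log\cH\le2E.\qedhere$$
\end{proof}

For tangent vectors $\mu$ at $y$ and $\nu$ at $x$, put $q(\mu)=\int_Y|\mu|^2e$ and $q'(\nu)=\int_Y|\nu\circ f|^2e$.

\begin{lem}\label{lem:hess}
We have $d_yE^2\le CEq$ and $d_xE^2\le CEq'$. Furthermore
$$
-Cq\le\Hess_yE\le4q,\qquad |d_xd_yE(\nu,\mu)|^2\le Cq'(\nu)q(\mu).
$$
At $y=x$, $\Hess_yE=4\|\cdot\|^2$.
\end{lem}

\begin{proof}
The first variation of the hyperbolic metric of $X$ in the direction $\nu$ is the real part $k$ of a holomorphic quadratic differential, with $|k|\le C|\nu|$ \cite{ah}. For a \emph{fixed} map $f$, all the stated bounds follow from \eqref{eq:energy}. Since $f$ is critical, the first derivatives of $E$ are those at fixed $f$.

The second derivative in directions $v,v'$ has the additional term $-\langle a_v,\mathcal J^{-1}a_{v'}\rangle$. Here $\mathcal J$ is the Jacobi operator, and $a_v(V)$ is the mixed derivative of the energy in $v$ and in a variation $V$ of $f$. As $X$ is negatively curved, $\langle\mathcal JV,V\rangle\ge\int|\nabla V|^2$. By \eqref{eq:energy}, $|a_\mu(V)|\le C\int|\mu||df||\nabla V|$. For the target we have, with $f_j=df(e_j)$ for an orthonormal frame $e_j$,
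$$
a_\nu(V)=\int\sum_j\Big(k(\nabla_jV,f_j)+\tfrac12(\nabla_Vk)(f_j,f_j)\Big)=\tfrac12\int\sum_jk(\nabla_jV,f_j).
$$
The second equality uses the symmetry of $\nabla k$, an integration by parts, and the harmonicity of $f$ (compare \cite{ya}). Thus $\langle a_\mu,\mathcal J^{-1}a_\mu\rangle\le Cq(\mu)$ and $\langle a_\nu,\mathcal J^{-1}a_\nu\rangle\le Cq'(\nu)$, and the bounds follow. At $y=x$, $a_\mu(V)$ is a multiple of the pairing of $\mu$ with $\bar\partial V$, which vanishes because $\mu$ is harmonic.
\end{proof}

From now on $U\times\T$ carries the metric $\omega_0$ on $U$ and $\omega$ on $\T$, unless otherwise stated. By Proposition~\ref{prop:metric}(i) and the thickness of $X$, both $q$ and $q'$ have trace at most $CE$. Hence \eqref{eq:tn} gives
\begin{equation}\label{eq:key}
|dE|\le CE,\qquad |dd^c_yE|_1+|d_xd_yE|_1\le CE .
\end{equation}

\section{Counting mapping classes of small energy}\label{sec:count}

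Let $\mathcal N(x,y,u)$ be the number of $\phi\in\Mg$ with $E(x,\phi y)\le u$.

\begin{prop}\label{prop:count}
\begin{enumerate}
\item[(i)] For $x\in U$, $y\in\T$ and $u\ge g$, we have $\mathcal N(x,y,u)\le e^{C\sqrt{gu}}$.
\item[(ii)] Fix $K\ge1$. For all sufficiently large $g$, all $x\in U'$ and all $y\in\T$, we have $\mathcal N(x,y,Kg)\le e^{Cg}$. If this number is not zero, then $N(y)\le g/K$.
\end{enumerate}
\end{prop}

The point of (ii) is that $C$ does not depend on $K$.

\begin{proof}
We count homotopy classes of harmonic diffeomorphisms $f:Y\to X$ with energy $E\le u$. Triangulate $Y_0$ by triangles which are uniformly bi-Lipschitz to a fixed one. Let $G$ be the $1$-skeleton together with one untwisted arc across each collar. This is a connected graph of bounded valence with at most $Cg$ edges, and $f|_G$ determines the class of $f$. For each edge $a$, let $L_a\ge1$ be a bound for $|df|$ on the triangles near its endpoints. By \eqref{eq:bochner} and the mean value inequality, we may assume
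\begin{equation}\label{eq:La}
\sum_aL_a^2\le CE .
\end{equation}

Consider an edge $a$ crossing $C_\gamma$, and lift $f|_{C_\gamma}$ to the corresponding annular covering of $X$. The core of this covering has length between $c$ and $CL_a$, and the endpoints of $f(a)$ lie within $CL_a$ of it. So $f(a)$ is homotopic to a path of length $\le CL_a$, followed by the $t_\gamma$-th power of the image of a boundary loop. Some segment across the flat cylinder $C_\gamma$ has image of length at most $C(E_\gamma+1/\ell_\gamma)$, where $E_\gamma$ is the energy on $C_\gamma$. Hence $\sum|t_\gamma|\le CE$, and there are at most $e^{C\sqrt{Nu}}$ vectors $(t_\gamma)$.

It remains to count the maps $f':G\to X$ obtained by omitting these powers. Move the images of the vertices to nearby points of a fixed maximal $1$-separated set $Z\subset X$. Every edge $a$ still has image of length $\le CL_a$. From a given point of $Z$ there are at most $Ce^L$ homotopy classes of paths of length $\le L$ ending in $Z$. Therefore:
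\begin{quote}
$(*)$ A sequence of $r$ such paths of total length $\le L$, each starting at an already known point, can be chosen in at most $e^{C(r+L)}$ ways.
\end{quote}
The image of one vertex has at most $Cg$ possibilities, and $\sum L_a\le C\sqrt{gu}$. This proves (i).

Now let $u=Kg$ and $x\in U'$. The terms $o(g)$ below are uniform in $x$, $y$ and $f$.

\emph{Step 1. For fixed $R$, only $o(g)$ vertices lie within $R$ of a collar or have injectivity radius $\le R$.} Such a vertex lies on an essential closed edge path in $Y_0$ with at most $C(R)$ edges. Each free homotopy class arises from at most $C(R)$ vertices, since the path stays near its geodesic or near the boundary of its collar. For any $L$, by \eqref{eq:La}, at most $C(R)Kg/L^2$ of these paths contain an edge with $L_a>L$. The others are mapped to loops of length $\le C(R)L$, which represent $o(g)$ classes by Lemma~\ref{lem:good}. As $L$ is arbitrary, the claim follows. In particular $N(y)=o(g)$.

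\emph{Step 2. For fixed $D$, only $o(g)$ vertices are mapped by $f$ to the set $B\subset X$ where the injectivity radius is $\le D$.} For fixed $r$, the $r$-neighborhood $B_r$ of $B$ has area $o(g)$. Apply Lemma~\ref{lem:E}(iii) to $\max(0,1-d(\cdot,B_1)/r)$. It shows that $f^{-1}(B_1)$ has area at most $o(g)+Kg/r$ for every $r$, hence $o(g)$. A vertex mapped to $B$ whose edges have $L_a\le L$ contributes area $\ge c/L^2$ to this set. At most $CKg/L^2$ vertices have an edge with $L_a>L$. The claim follows.

\emph{Step 3. The encoding.} Choose a maximal set of vertices at mutual distances $>2R$ in $G$. By Step 1, all but $o(g)$ of the disjoint $R$-balls around them contain at least $ce^{cR}$ vertices. So the set has at most $Ce^{-cR}g+o(g)$ elements. It is contained in a subtree $T\subset G$ with at most $CR$ edges for each element. Fix $R=R(K)$ so that $T$ has at most $g/K$ edges for large $g$. The tree $T$ does not depend on $f$. By \eqref{eq:La}, $f'(T)$ has length $\le Cg$, so there are at most $e^{Cg}$ possibilities for $f'|_T$.

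Join each vertex to $T$ by a fixed path with at most $2R$ edges. Each edge $a$ then extends to a path $\hat a$ with both ends in $T$. The class of $f'$ is determined by $f'|_T$ and the classes of the paths $f'(\hat a)$. Call $a$ \emph{regular} if all edges $a'$ of $\hat a$ have $L_{a'}\le L$, and the initial point of $f'(\hat a)$ has injectivity radius $>C(R)L$, the constant being chosen so that this exceeds the length of $f'(\hat a)$. For regular $a$, the path $f'(\hat a)$ is homotopic to the shortest geodesic between its endpoints, so it is already known.

By Step 2, the number $r$ of irregular edges is at most $C(R)Kg/L^2+o(g)$. By \eqref{eq:La}, their paths $f'(\hat a)$ have total length at most $C(R)\sqrt{rKg}$. This is at most $g$ if $L=L(K)$ and $g$ are large. There are at most $e^{Cg}$ possible sets of irregular edges, and $(*)$ applies to each. Finally $e^{C\sqrt{NKg}}\le e^{g}$ by Step 1. This proves (ii).
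\end{proof}

By (i) and Lemma~\ref{lem:E}(i), the function $E(x,\cdot)$ is proper. Also $e^{-aE(x,\cdot)}$ is integrable for every $a>0$, since $\M_g$ has finite volume.

\begin{cor}\label{cor:mult}
Fix $\eta,b>0$, and put
$$
m(x)=\sup_{y\in\T}\sum_{\phi\in\Mg}\exp\big(bW(y)-\eta E(x,\phi y)\big).
$$
Then $m\le e^{C(\eta,b)g}$ on $U$. For all sufficiently large $g$,
$$\int_{U/\Mg}m\;d\!\vol_0\le e^{C(1+b)g}(2g)!.$$
\end{cor}

\begin{proof}
We have $W\le C\sqrt{NE}\le C\sqrt{gE}$. So Proposition~\ref{prop:count}(i) gives the first claim. It also shows that the terms with $E>Kg$ have sum at most $C(\eta)$, for a suitable $K=K(\eta,b)$. On $U'$, the other terms have $W\le Cg$ and are at most $e^{Cg}$ in number. Now use \eqref{eq:vol} on $U'$, and Lemma~\ref{lem:good}(ii) on its complement.
\end{proof}

\begin{lem}\label{lem:Z}
There is an absolute constant $a_0$ such that $\int_\T e^{-a_0E(x,y)}d\!\vol_0(y)\le e^{Cg}$ for all $x\in U$.
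\end{lem}

\begin{proof}
Put $Z(a)=\int e^{-a(E-E_0)}d\!\vol_0$, and let $\langle\cdot\rangle$ be the corresponding expectation. By Lemmas~\ref{lem:hess} and~\ref{lem:E}, the Weil--Petersson Laplacian satisfies
$$\Delta E\le8\int\K e\le8n+C\sqrt E\,\|s\|.$$
Both $\|s\|$ and $|\Delta E|$ are bounded by polynomials in $E$, since $\sup\K\le CE$. So we may integrate by parts, using cutoff functions of $E$. With $z=\langle\|s\|^2\rangle$ this gives
$$
az=\langle\Delta E\rangle\le8n+C\sqrt{(g+z)z}.
$$
For $a\ge a_0$ we get first $z\le Cg/a$, and then $az\le 8n+Cga^{-1/2}$. Therefore
$$
\frac{d}{da}\log\big(a^nZ(a)\big)=\frac na-\langle E-E_0\rangle\ge\frac na-\frac z8\ge-Cga^{-3/2}.
$$
As $a\to\infty$, Laplace's method and the last statement of Lemma~\ref{lem:hess} give $a^nZ(a)\to(\pi/2)^n$. Integrating from $a_0$ to $\infty$ proves the lemma.
\end{proof}

\section{Thom forms of the diagonal and a confined heat flow}\label{sec:flow}

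For a form $\tau$ on $U\times\T$, let $\tau^{(j)}$ be its component of degree $j$ in $x$. ``Invariant'' refers to the diagonal action of $\Mg$.

\begin{prop}\label{prop:thom}
There is a closed invariant $2n$-form $\tau_0$ on $U\times\T$, with support proper over $U$ and integral $1$ on each fiber $\{x\}\times\T$, such that
$$
\int_\T|\tau_0(x,y)|^2e^{E(x,y)}d\!\vol_\omega(y)\le e^{Cg}\qquad(x\in U).
$$
\end{prop}

\begin{proof}
View $s$ as a section of the pull-back of the tangent bundle of $\T$, equipped with the Weil--Petersson metric, connection and curvature $\Omega$. On each fiber $\|s\|$ is proper, and $s$ has a single zero, which is nondegenerate and positive. We use the formula of Mathai and Quillen \cite{mq}, in the form of \cite[Section 1.6]{bgv}. Let $\tau_0$ be the normalized Berezin integral of
$$
h\big(\tfrac12\|s\|^2+i\nabla s+\Omega\big),\qquad h(u)=e^{-u}\chi(u/R).
$$
Here $\chi$ is a cutoff function, and $R$ is so large that $|h^{(j)}(u)|\le2e^{-u}$ for $j\le 4n$ and the normalizing constant is within a factor $2$ of the Gaussian one. All the claims except the estimate are then standard.

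Multiplication by a decomposable element of an exterior algebra has operator norm at most the product of the norms of its factors. Expanding $h$ in its nilpotent argument therefore gives
$$
|\tau_0|\le C\exp\big(-\tfrac12\|s\|^2+|\nabla s|_1+C|\Omega|_1\big),
$$
where $|\Omega|_1$ is the projective tensor norm.

By the formula of Tromba and Wolpert \cite{tr,wo1}, the curvature tensor is an absolute multiple of
$$
\int D(\mu_1\bar\mu_2)\,\mu_3\bar\mu_4+\int D(\mu_1\bar\mu_4)\,\mu_3\bar\mu_2,\qquad D=2(2-\Delta)^{-1}.
$$
The operator $D$ has a positive symmetric kernel, and $D1=1$. Evaluation at a point $p$ has norm $\le C$ on the two base arguments, by Proposition~\ref{prop:metric}(i). It has norm $\K(p)^{1/2}$ on the two fiber arguments. Hence $|\Omega|_1\le C\int\K\le Cg$.

Write $\|s\|=z\sqrt g$. By \eqref{eq:tn} and Lemmas~\ref{lem:hess} and~\ref{lem:E},
$$
E\le Cg(1+z),\qquad |\nabla s|_1\le C\Big(E\int\K e\Big)^{1/2}\le Cg(1+z)^{5/4}.
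$$
Also $d\!\vol_\omega\le e^{CE}d\!\vol_0$. The factor $e^{-gz^2}$ thus dominates, and $|\tau_0|^2e^Ed\!\vol_\omega\le e^{Cg-a_0E}d\!\vol_0$. Now apply Lemma~\ref{lem:Z}.
\end{proof}

For a smooth function $F$ on $(\T,\omega)$, let $\|\cdot\|_F$ be the norm of $L^2(e^Fd\!\vol_\omega)$. Let $\delta_F=d^*-\iota_{\nabla F}$ be the adjoint of $d$ for this norm, and put $\mathcal E_F(u)=\|du\|_F^2+\|\delta_Fu\|_F^2$. The next lemma is a weighted form of the inequality of \cite{df,gr}.

\begin{lem}\label{lem:gap}
For a compactly supported $p$-form $u$ on $\T$,
$$
\frac{c\,(p-n)^2}{g}\|u\|_F^2\le\mathcal E_F(u)+\int|dd^cF|_1|u|^2e^Fd\!\vol_\omega .
$$
\end{lem}

\begin{proof}
Let $L=\omega\wedge=\{d,\theta\wedge\}$, and let $\Lambda$ be its pointwise adjoint. Recall the K\"ahler identities $[\Lambda,d]=-d^{c*}$ and $[\Lambda,d^c]=d^*$. They give
$$
n-p=[\Lambda,L]=-\{d^{c*},\theta\wedge\}+\{d,[\Lambda,\theta\wedge]\}.
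$$
Here $[\Lambda,\theta\wedge]$ is contraction with a vector of length $|\theta|$. The weighted adjoint of $d^{c*}$ is $d'=d^c+d^cF\wedge$. Hence
$$
|n-p|\,\|u\|_F\le C\sqrt g\,\big(\|du\|_F+\|\delta_Fu\|_F+\|d'u\|_F+\|d^{c*}u\|_F\big).
$$
The same identities give $[\Lambda,d^cF\wedge]=-\iota_{\nabla F}$, and therefore
$$\{d',d^{c*}\}=\{d,\delta_F\}+[dd^cF\wedge,\Lambda].$$
The last operator has pointwise norm at most $|dd^cF|_1$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:flow}
There is an absolute constant $\lambda$ with the following property. Let $k\le n-\eps g$ and $t>0$, and put $\eta=e^{-\lambda t}$. There are invariant, locally square integrable forms $\tau$ and $\sigma$ on $U\times\T$, of degrees $2n$ and $2n-1$, such that $\tau^{(k)}=\tau_0^{(k)}+(d\sigma)^{(k)}$ and, for almost every $x$,
$$
\|\tau(x,\cdot)\|^2_{\eta E}\le e^{Cg-c\eps^2gt},\qquad \|\sigma(x,\cdot)\|^2_{\eta E}\le te^{Cg}.
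$$
\end{prop}

\begin{proof}
Choose a smooth concave function $\psi$ with $\psi(u)=u$ on $[0,1]$, constant on $[2,\infty)$. For large $R$, put $F_r=e^{-\lambda r}R\,\psi(E/R)$ for $0\le r\le t$. By \eqref{eq:key}, uniformly in $R$ and $r$,
\begin{equation}\label{eq:F}
|dd^c_yF_r|_1+|d_xd_yF_r|_1\le CF_r .
\end{equation}
Let $\delta_r=\delta_{F_r}$ act in the variable $y$, and let $d=d_x+d_y$. Consider the equation
\begin{equation}\label{eq:heat}
\partial_r\tau_r=-\{d,\delta_r\}\tau_r=-\{d_y,\delta_r\}\tau_r-M_r\tau_r
\end{equation}
with initial value $\tau_0$. The metric $\omega$ does not depend on $x$. So, in orthonormal coordinates at $x$,
$$M_r=\{d_x,\delta_r\}=-\sum_a dx^a\wedge\iota_{\partial_a\nabla_yF_r}.$$
This operator has order zero and raises the $x$-degree by one. By a singular value decomposition, its pointwise norm is at most $|d_xd_yF_r|_1\le CF_r$.

Thus $x$ enters \eqref{eq:heat} only as a parameter. Locally in $x$, the equation is the heat equation of the complete metric $\omega$, perturbed by a first order operator with smooth compactly supported coefficients. Duhamel's series gives a unique $L^2$ solution. It lies in the domains of all powers of the Laplacian and depends smoothly on $x$. By uniqueness it is invariant. The form $d\tau_r$ solves the same equation with initial value $0$, so it vanishes. Hence
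$$
\tau_t=\tau_0+d\sigma_t,\qquad\sigma_t=-\int_0^t\delta_r\tau_r\,dr .
$$

Fix $x$, and let $u_r=\sum_{j\le k}\tau_r^{(j)}$. The equations for these components involve no others. Since $\partial_rF_r=-\lambda F_r$, we get
$$
\frac d{dr}\|u_r\|^2_{F_r}\le-2\mathcal E_{F_r}(u_r)+(C-\lambda)\int F_r|u_r|^2e^{F_r}d\!\vol_\omega .
$$
All components of $u_r$ have $y$-degree at least $n+\eps g$. By completeness, Lemma~\ref{lem:gap} applies to them. In view of \eqref{eq:F}, a large absolute $\lambda$ gives
$$
\frac d{dr}\|u_r\|^2_{F_r}\le-\mathcal E_{F_r}(u_r)-c\eps^2g\|u_r\|^2_{F_r}.
$$
By Proposition~\ref{prop:thom}, it follows that $\|u_t\|^2_{F_t}\le e^{Cg-c\eps^2gt}$ and $\int_0^t\|\delta_ru_r\|^2_{F_r}dr\le e^{Cg}$. Since $F_r\ge F_t$, the part of $\sigma_t$ of $x$-degree $\le k$ has squared $F_t$-norm at most $te^{Cg}$.

Finally let $R\to\infty$. Take $\tau$ and $\sigma$ to be weak limits in $L^2_{\mathrm{loc}}$ of $u_t$ and of this part of $\sigma_t$. The identity persists in the sense of distributions, and the bounds persist by lower semicontinuity.
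\end{proof}

\begin{thm}\label{thm:low}
Let $\eps,A>0$. For all sufficiently large $g$, all $k\le(3-\eps)g$ and all $i\ge0$,
$$
\dim H^k(\M_g;H^{\otimes i})\le(g+i)^{Ci}e^{-Ag}(2g)!.
$$
\end{thm}

\begin{proof}
Fix $t$, and take $\eta,\tau,\sigma$ from Proposition~\ref{prop:flow}, applied with $\eps/2$. Give $V=H^{\otimes i}$ the Hodge norm at each point of $\T$. A harmonic $1$-form on $X$ has sup norm at most $C$ times its $L^2$ norm. Pulling back by $f$ gives $\|v\|_y^2\le CE\|v\|_x^2$ for $v\in H$. The same holds with $x$ and $y$ exchanged, by Poincar\'e duality. With Proposition~\ref{prop:rho}(ii), it follows that the norms of $V$ at $x$ and at $\rho(y)$ differ by a factor at most $(CE)^{Ci}$.

Let $\mathfrak H$ be the Hilbert space of equivariant $V$-valued $k$-forms on $U$ which are square integrable on $U/\Mg$. For $\alpha\in\mathfrak H$ put
$$
\mathcal P\alpha(x)=\int_{y\in\T}\tau^{(k)}(x,y)\wedge\rho^*\alpha(y).
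$$
Measure values in the norm at $x$. Propositions~\ref{prop:metric} and~\ref{prop:rho}, and the injectivity of $\rho$, give
\begin{equation}\label{eq:ext}
\int_\T|\rho^*\alpha|^2e^{-\eta E}d\!\vol_\omega\le e^{Cg}(g+i)^{Ci}\,m(x)\,\|\alpha\|^2 .
\end{equation}
Here $m$ is the function of Corollary~\ref{cor:mult} for $\eta/2$ and an absolute $b$. We have used that $(CE)^{Ci}e^{-\eta E/2}\le(g+i)^{Ci}$ once $g\ge1/\eta$.

The evaluation map $\alpha\mapsto\mathcal P\alpha(x)$ has rank at most $4^n(2g)^i$. Its norm is bounded by \eqref{eq:ext} and the Cauchy--Schwarz inequality. Integrating over $x$, we obtain the Hilbert--Schmidt bound
\begin{equation}\label{eq:HS}
\|\mathcal P\|^2_{HS}\le(g+i)^{Ci}e^{Cg-c\eps^2gt}(2g)!
\end{equation}
for large $g$. The constants here do not depend on $t$.

Suppose that $\alpha$ is smooth and closed. We claim that $\mathcal P\alpha$ is cohomologous to $\alpha$. The pull-backs of $\rho^*\alpha$ by the two projections of $U\times\T$ are cohomologous as equivariant forms. So the claim holds with $\tau_0$ in place of $\tau$, because $\tau_0$ is closed and has fiber integral $1$. Next, multiply the identity $\tau^{(k)}-\tau_0^{(k)}=(d\sigma)^{(k)}$ by $\chi(E/R)\rho^*\alpha$, where $\chi$ is a cutoff function, and integrate over $y$. By \eqref{eq:key} the cutoff has bounded differential. So \eqref{eq:ext} and the bound on $\sigma$ show that the terms containing this differential tend to zero as $R\to\infty$. What remains is $\pm d\int_y\sigma^{(k-1)}\wedge\rho^*\alpha$. This proves the claim.

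The closed forms in $\mathfrak H$ map continuously onto $H^k(\M_g;V)$. The orthogonal complement of the kernel in the space of closed forms consists of closed and coclosed forms, which are smooth. On it $\langle\mathcal P\alpha,\alpha\rangle=\|\alpha\|^2$, by the claim. Hence $\dim H^k(\M_g;V)\le\|\mathcal P\|_{HS}^2$. It remains to choose $t$ so that $c\eps^2t\ge C+A$ in \eqref{eq:HS}.
\end{proof}

\section{Degrees above the middle and the associative Lie algebra}\label{sec:high}

Forgetting the marked points one at a time, the Leray spectral sequences give, for $h\ge2$,
\begin{equation}\label{eq:birman}
\dim H^q(\M_h^r;H^{\otimes j})\le(r+2)^r\max\dim H^p(\M_h;H^{\otimes j'}).
\end{equation}
The maximum is over $q-2r\le p\le q$ and $j\le j'\le j+r$. Indeed, the cohomology of each fiber is an extension of $H$ and at most $r+1$ trivial local systems of rank one.

\begin{lem}\label{lem:unif}
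Let $\eps>0$ and $u\ge1$. There is $B=B(\eps,u)$ such that, for all $h,j,p\ge0$ and $r\ge1$ with $2h-2+r>0$,
$$
\dim H^p(\M_h^r;H^{\otimes j})\le B\,C^h(2h)!\,(h+r+j)^{C(r+j)}\,u^{p-(3-\eps)h}.
$$
\end{lem}

\begin{proof}
If $p\ge(3-\eps)h$, or if $h$ is bounded, use Lemma~\ref{lem:graphs}(ii). Otherwise use \eqref{eq:birman} and Theorem~\ref{thm:low} with $e^{-A}=u^{-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Let $i\le Ag/\log g$. The degrees $k\le(3-\eps)g$ are covered by Theorem~\ref{thm:low}, applied with a larger $A$. By Poincar\'e duality, it remains to bound $H_c^k(\M_g;H^{\otimes i})$ for $k\le(3-\eps)g$.

The boundary of Harvey's bordification of $\T$ is equivariantly homotopy equivalent to the complex of curves \cite{hv,h86}. The equivariant spectral sequence of this pair gives
\begin{equation}\label{eq:ss}
\dim H^k_c(\M_g;H^{\otimes i})\le\sum_\Gamma\sum_{q\le k}\dim H^q(\widetilde G_\Gamma;H^{\otimes i}\otimes\mathrm{sgn}).
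\end{equation}
Here $\Gamma$ runs over the stable graphs of genus $g$, and $\widetilde G_\Gamma$ is the stabilizer of the corresponding system of curves. If $\Gamma$ has $m$ edges, then $\widetilde G_\Gamma$ is an extension of $G_\Gamma$ by $\Z^m$. The term $m=0$ has already been treated.

By Lemma~\ref{lem:graphs}(iii), the graphs with $m\ge Kg/\log g$ contribute at most $e^{(C+2A-K/3)g}(2g)!$. Fix $K$ so that this is at most $e^{-(A+1)g}(2g)!$.

Now let $1\le m<Kg/\log g$. There are at most $C^gg^{Cm}$ such graphs. We may pass to the subgroup of finite index which is an extension of the product of the groups $\pi_1(\M_{g_v}^{m_v})$ by $\Z^m$. For this subgroup, $H^{\otimes i}$ has a filtration with at most $(3m+1)^i$ quotients of the form $\bigotimes_vH_v^{\otimes j_v}$, where $\sum j_v\le i$. Apply the Hochschild--Serre spectral sequence, the K\"unneth formula, and Lemma~\ref{lem:unif} with $\eps/2$. Since $\sum g_v\ge g-m$ and $\sum m_v=2m$, the contribution of these graphs for given $m$ is at most
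$$
B^{m+1}C^g(2g)!\,g^{C(m+i)}\,u^{k-(3-\eps/2)(g-m)}\le e^{C(1+K+A)g}\,u^{-\eps g/3}\,(2g)!
$$
for large $g$. Choosing $u$ large completes the proof for $\M_g$.

For $\overline\M_g$, the stratification by stable graphs and Poincar\'e duality on the strata give
$$\dim H^k(\overline\M_g)\le\sum_\Gamma\dim H^{2n-2m-k}(G_\Gamma).$$
For $k\ge(3+\eps)g$, the right side is bounded by the estimates just made. The degrees $k\le(3-\eps)g$ follow by Poincar\'e duality on $\overline\M_g$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:a}$]
Put $r=w/2$. First we show that the total dimension is at least $C^{-r}r!$. Choose $m\in\{1,2\}$ with $2g-2+m=r$. By \eqref{eq:hz} and \eqref{eq:kon}, it suffices to see that $H^*(\M_g)\to H^*(\M_g^m)$ is injective. Pull-back to the universal curve and to its fiber square is injective, as one sees by multiplying by Euler classes and integrating over the fiber. This settles $m=1$. For $m=2$, a class in the kernel pulls back on the fiber square to the Gysin image of some class $\beta$ on the diagonal. Integrating along one factor gives $\beta=0$.

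By Lemma~\ref{lem:graphs}(ii), the summands of \eqref{eq:kon} with $m\ge Kr/\log r$ have total dimension at most $e^{(C-K)r}r!$. We fix $K$ large. For the other summands, $2g=r+o(r)$. The condition $|k-w/4|\ge\eps w$ then forces $|p-3g|\ge\eps g$ for every degree $p$ which occurs in \eqref{eq:birman} with $q=w-k$. Moreover $(m+2)^m\le e^{CKr}$ and $j'\le m$. Theorem~\ref{thm:main}, with a sufficiently large constant, now gives the result.
\end{proof}

\section{Concluding remarks and problems}

\begin{remark}
The argument is non-constructive, and it gives no explicit rate for $\eps_g$ in Corollary~\ref{cor:main}. In particular it does not isolate a single degree.
\end{remark}

\begin{problem}
Determine the width of the window in Corollary~\ref{cor:main}. Does $H^{3g-3}(\M_g;\Q)$ itself have dimension $(2g)!\,e^{O(g)}$?
\end{problem}

\begin{problem}
For even rank $g$, the Euler characteristic of the commutative graph complex with even orientation has sign $(-1)^{g/2}$ when $g$ is large \cite{bo}. This is compatible with concentration at graphs with $5g/2+o(g)$ edges, the middle of the range in which the homology can be nonzero. Does this concentration hold? We do not know a substitute for the K\"ahler identities in that case.
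\end{problem}

\end{document}
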